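# Undecidable twisted conjugacy in right-angled Artin groups, and a virtually CAT(0) group that is not CAT(0)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a right-angled Artin group $A$ with unsolvable twisted conjugacy problem. The conjugacy problem is unsolvable in $\operatorname{Aut}(A)$, in $\operatorname{Out}(A)$, and in every group commensurable with either. We also construct a group that is not CAT(0) but has a CAT(0) subgroup of index two, which answers a long-standing question. Finally, we show that Thompson's group $V$ has unsolvable twisted conjugacy problem.

## 1. Introduction

Let $\phi$ be an automorphism of a group $G$. Elements $u,u'\in G$ are *$\phi$-twisted conjugate* if $u'=\phi(g)^{-1}ug$ for some $g\in G$. Deciding this relation is a key step in passing from the conjugacy problem in $G$ to the conjugacy problem in extensions of $G$ [BMV].

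Cox [Cox] solved the twisted conjugacy problem for the Houghton groups $H_n$, $n\ge2$. He also proved that every group commensurable with $H_n$ has solvable conjugacy problem. Such statements fail for groups built for the purpose [CM, BMV]. The question is whether the standard classes with solvable conjugacy problem are as robust as Houghton's groups. We give negative answers for three of them.

### Right-angled Artin groups

The right-angled Artin group (RAAG) of a finite graph is generated by the vertices, subject to the relations that adjacent vertices commute. Its conjugacy problem is solvable in linear time [CGW].

Twisted conjugacy is decidable in free groups [BMMV], free abelian groups, braid groups [GV] and some large-type Artin groups [BV]. Martino [Ma] recently solved the conjugacy problem in mapping tori of torsion-free one-ended hyperbolic groups. For general RAAGs, the best result we know is due to Crowe [Cr]: twisted conjugacy is decidable for length-preserving automorphisms.

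Conjugacy *of automorphisms* is decidable in $\mathrm{GL}_n(\mathbb Z)$ [Gr], for Dehn twists of free groups [CL], and for Dehn twists of free products of free abelian groups [DT]. For RAAGs it was open even for Dehn twists; compare [DT, Question 1.3].

**Theorem A.** *There are a RAAG $A$, defined by a finite chordal graph, and an automorphism $\Phi$ of $A$ with the following properties.*

1. *The $\Phi$-twisted conjugacy problem in $A$ is unsolvable.*
2. *Each of the following questions about an input $\Psi\in\operatorname{Aut}(A)$ is undecidable. Is $\Psi$ conjugate to $\Phi$ in $\operatorname{Aut}(A)$? In $\operatorname{Out}(A)$? Is $A\rtimes_\Psi\mathbb Z$ isomorphic to $A\rtimes_\Phi\mathbb Z$? Is it commensurable with it?*
3. *Every group commensurable with $A\rtimes_\Phi\mathbb Z$, with $\operatorname{Aut}(A)$, or with $\operatorname{Out}(A)$ has unsolvable conjugacy problem.*

The groups $\operatorname{Aut}(A)$ and $\operatorname{Out}(A)$ are finitely presented [Day]. The automorphisms we use are products of commuting transvections and partial conjugations.

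Earlier undecidability results for RAAGs concern their subgroups. Subgroup membership is undecidable exactly when the graph is not chordal [KWM, Ka], so it is *decidable* in our group $A$.

### CAT(0) groups

A group is *CAT(0)* if it acts properly and cocompactly by isometries on a proper CAT(0) space. Such groups have solvable conjugacy problem [BH, III.Γ.1.12]. The analogue of Cox's theorem would follow for all of them if every virtually CAT(0) group were CAT(0).

Whether this holds is a long-standing question, recorded as open in October 2026 in [HNN]. Positive answers are known for finite extensions of centreless CAT(0) Leary–Minasyan groups [HNN] and for some finite extensions of RAAGs [Cr]. In general the answer is no.

**Theorem B.** *The group*
$$\big\langle\, D_\infty\times F(a,a')\times F(b,b'),\ s\ \big|\ s^{-1}as=ab\,\big\rangle$$
*is not CAT(0), but it has a subgroup of index two that is the fundamental group of a compact non-positively curved space. There is also a torsion-free group with these two properties. For every finite group $Q\neq1$, there is a CAT(0) group $N$ and a semidirect product $N\rtimes Q$ that is not CAT(0).*

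Here $D_\infty$ is the infinite dihedral group and $F(\cdot,\cdot)$ is a free group of rank two.

### Thompson's group V

The group $V$ contains the Houghton groups and has solvable conjugacy problem [Hi]. Twisted conjugacy is decidable in Thompson's group $F$ [BuMV], while ordinary conjugacy is undecidable in the higher-dimensional group $2V$ [Sa].

**Theorem C.** *There is an automorphism $\psi$ of $V$ for which the $\psi$-twisted conjugacy problem is unsolvable.*

Sections 2–4 prove Theorem A, Section 5 proves Theorem B, and Section 6 proves Theorem C. The three proofs are independent. We do not decide whether a *finite* extension of a CAT(0) group can have unsolvable conjugacy problem.

**Conventions.** We write $g^h=h^{-1}gh$ and compose maps from right to left. Groups are *commensurable* if they have isomorphic subgroups of finite index. Throughout, $K\subset\mathbb N$ is a fixed recursively enumerable set that is not recursive.

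The *mapping torus* of $\phi$ is $G\rtimes_\phi\mathbb Z=\langle G,t\mid g^t=\phi(g)\rangle$. For $u,g\in G$ we have $(tu)^g=t\,\phi(g)^{-1}ug$, and every element of the mapping torus has the form $(tu)^jg$. Hence
$$u,u'\text{ are $\phi$-twisted conjugate}\iff tu,\ tu'\text{ are conjugate in }G\rtimes_\phi\mathbb Z.\tag{1}$$

## 2. Computation in a free abelian group

We simulate a machine by translations of a lattice, where each translation may be used only inside a given coordinate subspace.

### An arithmetic machine

We use the standard encoding of Minsky and Conway [Mi, Con], which also underlies [Ka].

A register machine has a finite set $Q$ of states, including an initial state $q_0$ and a halting state $q_*$. Each state $q\ne q_*$ carries one instruction, of one of two kinds:

- increment a register and go to $q'$;
- if a register is positive, decrement it and go to $q'$, and otherwise go to $q''$.

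Some register machine halts on input $e$ exactly when $e\in K$. Add a spare register, which also starts with the value $e$ and is untouched during the computation. Add a final routine that empties all registers just before halting.

Encode the registers as exponents of distinct primes, using $2$ for the input register and $3$ for the spare one. An increment at the prime $p$ becomes $(q,n)\mapsto(q',pn)$. A test becomes
$$(q,pn)\mapsto(q',n),\qquad (q,pn+b)\mapsto(q'',pn+b)\quad(0<b<p).$$
We obtain a partial function $f$ on $Q\times\mathbb Z$. It is a union of finitely many *branches* with disjoint domains, each of the form
$$(q,\,an+b)\longmapsto(q',\,a'n+b')\qquad(n\in\mathbb Z).\tag{2}$$

Let $\equiv$ be the equivalence relation generated by $\xi\equiv f(\xi)$. Since $f$ is a function, two points are equivalent exactly when their forward orbits meet. Therefore $(q_0,6^e)\equiv(q_*,1)$ if and only if $e\in K$. If $e\notin K$, the exponent of $3$ equals $e$ along the whole forward orbit of $(q_0,6^e)$. So the points $(q_0,6^e)$ with $e\notin K$ are pairwise inequivalent.

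### Rules

Let $X$ consist of the states in $Q$, two letters $x,y$, and two new letters $s,s'$ for each branch. Put $d=|X|$, so $d\ge6$. Let $M$ be the free abelian group on $X$, written multiplicatively.

A *rule* $r$ consists of a three-element set $S_r\subset X$ and an element $c_r$ of $M_r:=\langle S_r\rangle$. It permits the *moves*
$$m\longrightarrow mc_r^{\pm1}\qquad\text{for }m\in M_r.$$
For each branch (2), with its letters $s,s'$, we take five rules:

| type | $S_r$ | $c_r$ |
|---|---|---|
| 1 | $\{q,s,x\}$ | $q^{-1}s\,x^{-b}$ |
| 2 | $\{s,x,y\}$ | $x^{-a}y$ |
| 3 | $\{s,s',y\}$ | $s^{-1}s'$ |
| 4 | $\{s',x,y\}$ | $y^{-1}x^{a'}$ |
| 5 | $\{s',q',x\}$ | $s'^{-1}q'x^{b'}$ |

For every three-element set $S\subset X$ we also take an *idle* rule, with $S_r=S$ and $c_r=1$. The idle rules matter only in Section 4.

Write $m\approx m'$ if some sequence of moves leads from $m$ to $m'$. This is an equivalence relation.

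**Lemma 2.1.** *For $q,q'\in Q$ and $n,n'\in\mathbb Z$, we have $qx^n\approx q'x^{n'}$ if and only if $(q,n)\equiv(q',n')$.*

*Proof.* The branch (2) is simulated by
$$qx^{an+b}\approx sx^{an}\approx sy^n\approx s'y^n\approx s'x^{a'n}\approx q'x^{a'n+b'}.$$

For the converse, call the letters other than $x,y$ *control letters*. Call the following elements *pure*, and give them the indicated *values* in $Q\times\mathbb Z$:
$$qx^n\mapsto(q,n),\qquad sx^ny^k\mapsto(q,\,n+ak+b),\qquad s'x^ny^k\mapsto(q',\,n+a'k+b').$$
In the last two cases, the data are those of the branch to which $s$ or $s'$ belongs.

Consider a shortest sequence of moves between two pure elements. It has no idle moves, and no move is followed by its inverse. Suppose that some term is not pure. The first such term arises from a rule $r$ of type 1, 3 or 5, and the two control letters of $S_r$ occur in it with exponents $2$ and $-1$.

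No other non-idle rule contains both of these letters, so the next move must repeat the previous one. The exponents become $(3,-2)$, then $(4,-3)$, and so on. The sequence never returns to a pure element, a contradiction.

Thus all terms are pure. Between pure elements, moves of types 1, 2, 4 and 5 preserve the value. A move of type 3 exchanges the values $(q,ak+b)$ and $(q',a'k+b')$, which are equivalent. ∎

Put $m_e=q_0x^{6^e}$ and $m_*=q_*x$. We have proved the following.

**Proposition 2.2.** *We have $m_e\approx m_*$ if and only if $e\in K$. The elements $m_e$ with $e\notin K$ are pairwise inequivalent.*

## 3. The right-angled Artin group

Let $B_1$ and $B_2$ be free abelian of ranks $d+1$ and $d+2$. Take one generator $v_r$ for each rule, and put
$$A_0=\langle M,\ v_r\mid [v_r,M_r]=1\text{ for all }r\rangle,\qquad A=A_0*B_1*B_2.$$
Then $A$ is a RAAG. Its graph consists of the clique $X$, a vertex $v_r$ joined to $S_r$ for each $r$, and two further disjoint cliques. This graph is chordal.

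Define $\phi\in\operatorname{Aut}(A_0)$ by $\phi|_M=\mathrm{id}$ and $\phi(v_r)=v_rc_r$. For $m\in M$, define $\Phi_m\in\operatorname{Aut}(A)$ by
$$\Phi_m|_{A_0}=\phi,\qquad \Phi_m(b)=mbm^{-1}\ \ (b\in B_1),\qquad \Phi_m(b)=m_*bm_*^{-1}\ \ (b\in B_2).$$
These maps respect the relations. Their inverses are obtained by inverting $c_r$, $m$ and $m_*$. The automorphism in Theorem A is $\Phi=\Phi_{m_*}$.

### The mapping tori

Put $P=\langle t\rangle\times M$ and $P_r=\langle t\rangle\times M_r$. The relation $v_r^t=v_rc_r$ can be rewritten as $t^{v_r}=tc_r^{-1}$. So $E=A_0\rtimes_\phi\mathbb Z$ is a multiple HNN extension of $P$, in which the stable letter $v_r$ acts on $P_r$ by
$$(t^kn)^{v_r}=t^k\,n\,c_r^{-k}\qquad(n\in M_r,\ k\in\mathbb Z).\tag{3}$$

In $G_m=A\rtimes_{\Phi_m}\mathbb Z$, the remaining relations say that $tm$ commutes with $B_1$ and that $tm_*$ commutes with $B_2$. Thus
$$G_m=C_1*_{\langle tm\rangle}E*_{\langle tm_*\rangle}C_2,\qquad C_1=B_1\times\langle tm\rangle,\quad C_2=B_2\times\langle tm_*\rangle.$$
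Killing $B_1$ and $B_2$ retracts $G_m$ onto $E$.

**Lemma 3.1.** *Let $n,n'\in M$ and $k\neq0$. Then $(tn)^k$ and $(tn')^l$ are conjugate in $G_m$ if and only if $k=l$ and $n\approx n'$.*

*Proof.* If $n\in M_r$, then by (3) conjugation by $v_r^{\pm1}$ takes $(tn)^k$ to $(tnc_r^{\mp1})^k$. This proves sufficiency.

Conversely, conjugacy forces $k=l$, by counting the exponent of $t$. By the retraction, there is a conjugator $g\in E$. Write it in reduced form as $g=p_0w_1p_1\cdots w_jp_j$, where $p_i\in P$ and each $w_i$ is a stable letter or its inverse.

If $j=0$, then $n=n'$, because $P$ is free abelian. If $j>0$, Britton's lemma gives a pinch in the word $g^{-1}(tn)^kg$. Since $g$ is reduced and $P$ is abelian, that pinch is $w_1^{-1}(tn)^kw_1$. So $w_1=v_r^{\pm1}$ with $n^k\in M_r$, and hence $n\in M_r$. The pinch equals $(tnc_r^{\mp1})^k$, and we finish by induction on $j$. ∎

By (1), Lemma 3.1 and Proposition 2.2, the elements $m_e$ and $m_*$ are $\Phi$-twisted conjugate exactly when $e\in K$. **This proves Theorem A(1).**

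### Conjugacy of automorphisms

**Lemma 3.2.** *If $m\approx m'$, then $\Phi_m$ and $\Phi_{m'}$ are conjugate in $\operatorname{Aut}(A)$.*

*Proof.* Each move is a $\phi$-twisted conjugation by some $v_r^{\pm1}$. So $m'=\phi(g)^{-1}mg$ for some $g\in A_0$. Let $\Theta$ fix $A_0*B_2$ pointwise and send $b\in B_1$ to $g^{-1}bg$. For $b\in B_1$,
$$\Phi_m\Theta(b)=\phi(g)^{-1}m\,b\,m^{-1}\phi(g)=m'g^{-1}\,b\,g\,m'^{-1}=\Theta\Phi_{m'}(b).$$
The two compositions also agree on $A_0*B_2$. ∎

Let $T$ be the Bass–Serre tree of the splitting of $G_m$ with vertex groups $P,C_1,C_2$. These are free abelian of ranks $d+1,d+2,d+3$, and we refer to vertices of *type* $P$, $C_1$ or $C_2$. The edge groups are the groups $P_r$, of rank $4$, together with $\langle tm\rangle$ and $\langle tm_*\rangle$. We need two observations.

**(T1)** *A finitely generated abelian subgroup of rank at least $6$ fixes exactly one vertex.* If it fixed none, it would act by translations on a line. A subgroup of corank one would then fix an edge, which the ranks forbid. For the same reason it cannot fix two vertices.

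**(T2)** *An element that fixes a vertex of type $C_1$ and some other vertex is conjugate to a power of $tm$.* Indeed, it fixes an edge at the first vertex. The same holds for $C_2$ and $tm_*$.

**Lemma 3.3.** *If $G_m$ and $G_{m_*}$ are commensurable, then $m\approx m_*$.*

*Proof.* Call a finitely generated abelian subgroup *highest* if none of its finite-index subgroups lies in a finitely generated abelian subgroup of larger rank. Let $H$ have finite index in $G_m$ or in $G_{m_*}$. By (T1), the highest subgroups of $H$ of rank at least $6$ are exactly the finite-index subgroups of its vertex stabilizers.

In $G_{m_*}$, both $C_1$ and $C_2$ contain $tm_*$. So every finite-index subgroup of $G_{m_*}$ has highest subgroups of ranks $d+2$ and $d+3$ that intersect nontrivially. By hypothesis, some finite-index subgroup of $G_m$ has such a pair too.

Hence some nontrivial element of $G_m$ fixes a vertex of type $C_1$ and a vertex of type $C_2$. By (T2), nonzero powers of $tm$ and $tm_*$ are conjugate. Lemma 3.1 gives $m\approx m_*$. ∎

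Automorphisms that are conjugate in $\operatorname{Out}(A)$ have isomorphic mapping tori. So, by Lemmas 3.2 and 3.3, each statement below implies the next, and the last implies the first:

- $e\in K$;
- $\Phi_{m_e}$ and $\Phi$ are conjugate in $\operatorname{Aut}(A)$;
- they are conjugate in $\operatorname{Out}(A)$;
- their mapping tori are isomorphic;
- their mapping tori are commensurable.

The map $m\mapsto\Phi_m\Phi_1^{-1}$ is a homomorphism $M\to\operatorname{Aut}(A)$, so a word for $\Phi_{m_e}$ in fixed generators is computable from $e$. **This proves Theorem A(2).**

## 4. Passing to commensurable groups

Unsolvability of the conjugacy problem is not a commensurability invariant [CM], so part (3) needs a further argument.

**Lemma 4.1.** *Let $G$ be finitely generated, let $g_*\in G$, and let $(g_e)$ be a computable sequence of elements of $G$. Suppose that*

- *(a) $g_e$ is conjugate to $g_*$ for every $e\in K$;*
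- *(b) for each $k\ge1$, each conjugacy class contains $g_e^k$ for only finitely many $e\notin K$.*

*Then every group $G'$ commensurable with $G$ has unsolvable conjugacy problem.*

*Proof.* Let $H$ be a common finite-index subgroup, and write $G=\bigcup_{i=1}^j\tau_iH$. Choose $k\ge1$ so that all $k$th powers in $G$ lie in $H$. Let $K'$ be the set of $e$ for which $g_e^k$ is conjugate in $G'$ to one of the elements $(g_*^k)^{\tau_i}$. If $G'$ has solvable conjugacy problem, then $K'$ is recursive, by Schreier rewriting.

By (a), $K\subseteq K'$. Each conjugacy class of $G'$ is a finite union of orbits under conjugation by $H$. So the elements $g_e^k$ with $e\in K'$ lie in finitely many conjugacy classes of $G$. By (b), $K'\setminus K$ is finite. Hence $K'$ is not recursive. ∎

Let $\Sigma$ be the finite group of automorphisms of $M$ that permute $X\cup X^{-1}$.

**Lemma 4.2.** *Let $k\ge1$. If $\Phi_m^k$ and $\Phi_{m'}^k$ are conjugate in $\operatorname{Out}(A)$, then $m'\approx\sigma(m)$ for some $\sigma\in\Sigma$.*

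*Proof.* Let $H\le G_m$ and $H'\le G_{m'}$ be the subgroups $\langle A,t^k\rangle$. They are the mapping tori of the two powers. So there is an isomorphism $\theta:H\to H'$ with $\theta(A)=A$ and $\theta(t^k)\in t^kA$.

By (T1), the vertex stabilizers in $H$ and $H'$ are exactly the maximal finitely generated abelian subgroups of rank at least $6$. Their ranks determine their types. Thus $\theta$ preserves vertex stabilizers and types. Since $G_{m'}=H'P$, the group $H'$ is transitive on vertices of type $P$. After composing with an inner automorphism, we may assume that $\theta$ preserves $\bar P=\langle t^k\rangle\times M$.

The intersection of $\bar P$ with any other vertex stabilizer fixes an edge at the vertex of $P$. Among such intersections of rank $4$, the maximal ones are therefore the groups $\bar P_r=\langle t^k\rangle\times M_r$. So $\theta$ permutes these groups.

Because of the idle rules, $S_r$ runs over all three-element subsets of $X$. Hence $\bigcap_r\bar P_r=\langle t^k\rangle$, and so $\theta(t^k)=t^k$. Also, $\theta$ permutes the groups $M_r=\bar P_r\cap A$. It therefore permutes their intersections of rank one, which are the groups $\langle\xi\rangle$ with $\xi\in X$. Thus $\sigma=\theta|_M$ lies in $\Sigma$.

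The element $(tm)^k$ fixes a vertex of type $P$ and a vertex of type $C_1$. So does its image $(t\sigma(m))^k$. By (T2), this image is conjugate in $G_{m'}$ to a power of $tm'$. Now apply Lemma 3.1. ∎

For $G=A\rtimes_\Phi\mathbb Z$, apply Lemma 4.1 with $g_e=tm_e$ and $g_*=tm_*$. Both hypotheses follow from Lemma 3.1 and Proposition 2.2.

For $G=\operatorname{Aut}(A)$ or $\operatorname{Out}(A)$, take $g_e=\Phi_{m_e}$ and $g_*=\Phi$. Hypothesis (a) follows from Lemma 3.2. By Lemma 4.2 and Proposition 2.2, a conjugacy class contains $g_e^k$ for at most $|\Sigma|$ values $e\notin K$. **This proves Theorem A(3).**

## 5. A virtually CAT(0) group that is not CAT(0)

For an isometry $g$, put $|g|=\lim_n d(y,g^ny)/n$. This is independent of $y$ and invariant under conjugation. In a proper cocompact action on a CAT(0) space, it is positive when $g$ has infinite order [BH, II.6.10].

Put $F_1=F(a,a')$ and $F_2=F(b,b')$. The idea is that these two factors must act orthogonally, which forces $|ab|>|a|$, unless there is a central direction along which they can be sheared. Such a direction can exist in a finite-index subgroup without existing in the whole group.

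### Orthogonality

The next lemma combines cocompactness of centralizers (compare [Ru]) with the argument behind the splitting theorems [BH, II.6.21], [Mo]. Translation lengths were used as an obstruction to CAT(0) actions by Gersten [Ge].

**Lemma 5.1.** *Let $G$ act properly and cocompactly by isometries on a proper CAT(0) space $Y$. Let $S\subset G$ be a finite set whose centralizer $F$ is free of rank two. Then*
$$|ab|^2\ge|a|^2+|b|^2\qquad\text{for all }a\in F,\ b\in S.$$

*Proof.* **Step 1: a minimal convex set.** Choose $R$ so that
$$Z=\{y\in Y: d(y,hy)\le R\text{ for all }h\in S\}$$
is nonempty. This set is closed, convex and $F$-invariant.

Let $L$ be compact with $GL=Y$. If $gL$ meets $Z$, then each $h^g$ with $h\in S$ moves a point of $L$ by at most $R$. By properness, only finitely many tuples $(h^g)_{h\in S}$ arise in this way. Elements giving the same tuple lie in the same coset $Fg$. Hence $F$ acts cocompactly on $Z$.

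By compactness and Zorn's lemma, $Z$ contains a minimal nonempty closed convex $F$-invariant set $C$. Every continuous convex $F$-invariant function on $C$ is constant, since each nonempty sublevel set is all of $C$.

**Step 2: projection to $C$.** Let $p:Y\to C$ be the nearest-point projection. It is $1$-Lipschitz and $F$-equivariant. We claim that if $g\in G$ commutes with $F$, then
$$p(gy)=y\qquad\text{for all }y\in C.\tag{4}$$

The functions $y\mapsto d(g^{\pm1}y,C)$ on $C$ are convex and $F$-invariant. So both are constant, with the same value $\delta=d(C,gC)$. Put $\tau=p\circ g:C\to C$. Then
$$d(g^{-1}\tau y,\,y)=d(\tau y,\,gy)=\delta=d(g^{-1}\tau y,\,C),$$
so $p(g^{-1}\tau y)=y$. By symmetry, $\tau$ and $p\circ g^{-1}$ are mutually inverse. Both are $1$-Lipschitz, so $\tau$ is an isometry of $C$, and it commutes with $F$.

The displacement function of $\tau$ is therefore constant. If it were positive, $\tau$ would have an axis [BH, II.6.8], and $F$ would fix the attracting endpoint of that axis in $\partial C$. But $F$ acts properly and cocompactly on $C$. So $C$ is Gromov hyperbolic and $\partial C$ is equivariantly identified with $\partial F$, where $F$ has no fixed point. Thus $\tau=\mathrm{id}$, which is (4).

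**Step 3: the inequality.** Take $y\in C$. By (4), the point $(ab)^ny=b^na^ny$ projects to $a^ny$. The angle at a projection point is at least $\pi/2$ [BH, II.2.4], so
$$d(y,(ab)^ny)^2\ \ge\ d(y,a^ny)^2+d(a^ny,b^na^ny)^2\ =\ d(y,a^ny)^2+d(y,b^ny)^2.$$
Divide by $n^2$ and let $n\to\infty$. ∎

### The examples

**Proposition 5.2.** *Let $D$ be a crystallographic group of isometries of $\mathbb R^n$ with trivial centre. Let $D_0\le D$ be a torsion-free subgroup of finite index whose linear parts all fix a unit vector $\epsilon$. Put*
$$G=\langle\, D\times F_1\times F_2,\ s\mid a^s=ab\,\rangle,$$
*and let $\rho:G\to D$ be the retraction that kills $F_1$, $F_2$ and $s$. Then $G$ is not CAT(0), while $N=\rho^{-1}(D_0)$ is the fundamental group of a compact non-positively curved space.*

*Proof.* Let $S$ be a finite generating set of $D\times F_2$ that contains $b$. Edge stabilizers in the Bass–Serre tree of $G$ are cyclic, so $D\times F_2$ fixes exactly one vertex. The centralizer of $S$ must fix that vertex, and so it lies in $D\times F_1\times F_2$. Since $D$ and $F_2$ have trivial centre, the centralizer equals $F_1$.

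If $G$ were CAT(0), Lemma 5.1 would give $|ab|>|a|$. This is impossible, because $a$ and $ab$ are conjugate.

Now put $W=D_0\times F_1\times F_2$. Let $d_1,\dots,d_j$ represent $D_0\backslash D$, and put $s_i=d_isd_i^{-1}$. The group $N$ acts on the same tree with one orbit of vertices and $j$ orbits of edges. Since $D$ commutes with $a$ and $b$, this gives
$$N=\langle\, W,\ s_1,\dots,s_j\mid a^{s_i}=ab\ \ (1\le i\le j)\,\rangle.$$

Let $T_1,T_2$ be the Cayley trees of $F_1,F_2$, with edges of length one. Define a homomorphism $\chi:F_1\times F_2\to\mathbb Z$ by
$$\chi(a)=1,\qquad\chi(b)=-1,\qquad\chi(a')=\chi(b')=0.$$
Let $W$ act on the CAT(0) space $\mathbb R^n\times T_1\times T_2$ by
$$(g,u_1,u_2)\cdot(z,y_1,y_2)=\big(gz+\chi(u_1,u_2)\,\epsilon,\ u_1y_1,\ u_2y_2\big).$$
This is an isometric action, because $D_0$ commutes with translation by $\epsilon$. It is free, proper and cocompact, because the actions of $F_1\times F_2$ on $T_1\times T_2$ and of $D_0$ on $\mathbb R^n$ are.

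In the three factors, $a$ has translation lengths $(1,1,0)$ and $ab$ has translation lengths $(0,1,1)$. So in the compact quotient space, both are represented by closed geodesics of length $\sqrt2$.

Attach $j$ flat cylinders of circumference $\sqrt2$, each joining the first oriented geodesic to the second. Attaching tubes along local isometries preserves non-positive curvature [BH, II.11.13]. The resulting compact space has fundamental group $N$. ∎

**Proof of Theorem B.** A crystallographic group has trivial centre when its point group fixes no nonzero vector. So Proposition 5.2 applies in each of the following cases.

- Take $D=D_\infty$ and $D_0=\mathbb Z$. This gives the displayed group.
- Take $D$ to be the Hantzsche–Wendt group. It is torsion-free, and its point group consists of the diagonal matrices in $\mathrm{SO}(3)$. Let $D_0$ be the preimage of a subgroup of order two. Then $G$ is torsion-free and $[G:N]=2$.
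- For a finite group $Q\ne1$, let $I$ be the augmentation ideal of $\mathbb ZQ$. The group $Q$ acts faithfully on $I$ and fixes no nonzero vector. Take $D=I\rtimes Q$ and $D_0=I$. Then $G=N\rtimes Q$. ∎

## 6. Twisted conjugacy in Thompson's group V

Let $\mathfrak C=\{0,1\}^{\mathbb N}$. Let $\mathcal G$ be the set of homeomorphisms between clopen subsets of $\mathfrak C$ that are locally prefix replacements $u\zeta\mapsto u'\zeta$. Then $V$ consists of the homeomorphisms of $\mathfrak C$ that lie in $\mathcal G$.

We build a machine into the normalizer of $V$, using the marker method of symbolic dynamics. The full normalizer is described in [BCMNO], but we do not need that description.

### Step 1: a permutation of configurations

Take a deterministic one-tape Turing machine that halts on input $e$ exactly when $e\in K$. Write its configurations as words in
$$\mathcal W=\{\vdash\}\,L^*\,Q\,R^*\,\{\dashv\},$$
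where $L$ and $R$ are disjoint copies of the tape alphabet. Each state letter records whether it faces left or right, towards the scanned cell.

The machine is then a list of rewriting rules $\ell_i\to r_i$ for $1\le i\le k$, where $\ell_i$ consists of a state and the letter it faces. A state facing an end marker inserts a blank.

We make two changes that do not affect halting. First, add a padding letter that the states simply step over, and let every rule insert one more padding letter just behind the new state. Second, give the states a parity bit that every rule flips. Now $r_i$ is longer than $\ell_i$, and the two contain different states.

Join configurations by an edge of colour $i$ when rule $i$ takes one to the other. At most one rule applies to each configuration, and rules increase length, so this graph is a forest. Let $w_e$ be the initial configuration for input $e$. If $e\notin K$, its component is infinite. If $e\in K$, its component is finite, since no word in it is longer than the halting configuration.

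Let $\pi_i$ be the involution of $\mathcal W$ that exchanges $\ell_i$ and $r_i$, and put $\alpha=\pi_k\cdots\pi_1$. We claim that
$$\text{the $\alpha$-orbit of $w_e$ is finite}\iff e\in K.\tag{5}$$
A finite component clearly gives a finite orbit. Conversely, if the orbit is finite, then applying $\pi_1,\dots,\pi_k$ cyclically traces a periodic walk in a tree. After entering a vertex, the walk leaves by the next colour present there. It must later return along that same edge. So it uses every edge at every vertex it visits, and the component is finite.

### Step 2: a homeomorphism normalizing V

Encode the letters by distinct binary words $11(01)^j00$ with $j\ge1$, and write $\bar w$ for the code of a word $w$. A letter code contains $11$ only at its start and $00$ only at its end. So distinct occurrences of letter codes in a binary word never overlap.

Fix $i$. Each of $\ell_i,r_i$ consists of left letters, then one state, then right letters, where $\vdash$ counts as left and $\dashv$ as right. If two such words overlap, their states must occupy the same position. Since $\ell_i$ and $r_i$ have different states, distinct occurrences of $\bar\ell_i,\bar r_i$ never overlap.

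Let $h_i$ exchange all occurrences of $\bar\ell_i$ and $\bar r_i$ simultaneously. A new occurrence would have to overlap a substituted word, so none is created. Thus $h_i$ is an involutive homeomorphism of $\mathfrak C$. Moreover, $h_i(u\zeta)=h_i(u)h_i(\zeta)$ whenever no occurrence straddles the cut.

Given a word $u$ and a point $\zeta$, choose a cut $\zeta=p\zeta'$, far to the right, that no occurrence straddles in $\zeta$ or in $u\zeta$. The same cut works for all nearby points. So the map $h_i(\zeta)\mapsto h_i(u\zeta)$ is locally the replacement of the prefix $h_i(p)$ by $h_i(up)$. It follows that $h_i\mathcal Gh_i=\mathcal G$.

Hence $h=h_k\cdots h_1$ normalizes $\mathcal G$ and $V$. Since codes begin with $1$, and $\dashv$ can occur only at the end of $\ell_i$ or $r_i$, we have
$$h(0\zeta)=0h(\zeta),\qquad h(\bar w\zeta)=\overline{\alpha(w)}\,h(\zeta)\quad(w\in\mathcal W).$$
In particular, $h$ preserves $J=1\mathfrak C$.

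### Step 3: adding two lines

Name the eight binary words of length three $a_0,a_1,a_2,b_0,b_1,b_2,c_1,c_2$. Let $\zeta$ range over $\mathfrak C$ and $\eta$ over $J$. Define a homeomorphism $f$ of $\mathfrak C$ by
$$a_1\zeta\mapsto a_2h(\zeta),\qquad b_1\zeta\mapsto b_2h(\zeta),\qquad c_1\zeta\mapsto c_2h(\zeta),\qquad c_2\zeta\mapsto c_1h(\zeta),$$
and, for $(i,i')=(0,0)$ and $(2,1)$,
$$b_i0\zeta\mapsto b_{i'}h(\zeta),\qquad b_i\eta\mapsto a_{i'}h(\eta),\qquad a_i\zeta\mapsto a_{i'}0h(\zeta).$$
Each piece has the form $\gamma h\gamma'$ with $\gamma,\gamma'\in\mathcal G$, so $fh^{-1}\in V$. Thus $\psi(g)=f^{-1}gf$ defines an automorphism of $V$. Elements $u,u'\in V$ are $\psi$-twisted conjugate exactly when $fu$ and $fu'$ are conjugate by an element of $V$.

Let $\mathcal N=(\{0,1,2\}\times\mathbb Z)\sqcup(\{1,2\}\times\mathcal W)$. Assign binary words to its elements by
$$[i,j]=a_i0^j\ \ (j\ge0),\qquad [i,j]=b_i0^{-j-1}\ \ (j<0),\qquad [i,w]=c_i\bar w.$$
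The sets $[\nu]J$ for $\nu\in\mathcal N$ are pairwise disjoint. We have $f([\nu]\eta)=[F\nu]h(\eta)$, where $F$ is the permutation
$$(0,j)\mapsto(0,j+1),\qquad(1,j)\mapsto(2,j)\mapsto(1,j+1),\qquad(i,w)\mapsto(3-i,\alpha(w)).$$
So $\Lambda=\{0\}\times\mathbb Z$ and $\Lambda'=\{1,2\}\times\mathbb Z$ are infinite orbits of $F$.

Say that a permutation $\sigma$ of $\mathcal N$ has *Houghton type* if it is eventually a translation on each of the six integer rays and moves only finitely many points $(i,w)$. It then induces an element $\hat\sigma\in V$, which sends $[\nu]\eta$ to $[\sigma\nu]\eta$ and fixes all other points.

Let $\tau_e$ transpose $(1,w_e)$ with $(0,0)$, and let $\tau'_e$ transpose $(1,w_e)$ with $(1,0)$. The elements $\hat\tau_e,\hat\tau'_e\in V$ are computable from $e$. Theorem C therefore follows from the next lemma.

**Lemma 6.1.** *The maps $f\hat\tau_e$ and $f\hat\tau'_e$ are conjugate by an element of $V$ if and only if $e\in K$.*

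*Proof.* Let $O$ be the $F$-orbit of $(1,w_e)$.

Suppose that $e\in K$. By (5), $O$ is finite, and its size is even. The permutation $F\tau_e$ splices $O$ into the line $\Lambda$, while $F\tau_e'$ splices it into $\Lambda'$.

Match the two resulting pairs of infinite orbits, starting with the identity far along their negative ends, and fix all other points. This gives a permutation $\sigma$ that conjugates $F\tau_e$ to $F\tau'_e$. Far along the positive ends, $\sigma$ equals $F^{\pm|O|}$. This is a translation on each ray, because $|O|$ is even. So $\sigma$ has Houghton type, and $\hat\sigma$ is the required conjugator.

Suppose that $e\notin K$, so that $O$ is infinite. Both homeomorphisms have exactly two fixed points, $b_00^\infty$ and $a_00^\infty$. Under $f\hat\tau'_e$, the orbit of any point of $[0,0]J$ has both fixed points in its closure.

Under $f\hat\tau_e$, a nonconstant orbit that accumulates at $b_00^\infty$ follows the negative half of $\Lambda$ up to $(0,0)$. It then stays in $c_1\mathfrak C\cup c_2\mathfrak C$ forever, so its closure misses $a_00^\infty$. Hence the two maps are not conjugate even in $\operatorname{Homeo}(\mathfrak C)$. ∎
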